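\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Y}{\mathbb Y}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathscr P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tv}{\pitchfork}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\crr}{cr}
\DeclareMathOperator{\gap}{gap}

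\title{Harmonic maps and wild Hitchin components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every split real simple Lie group, we show that the Hitchin section with prescribed higher order poles parametrizes a space of totally positive Stokes data. On a punctured surface of negative Euler characteristic the principal parts need only be regular: they may be ramified and may have several slopes. This extends to all ranks Gupta's parametrization of crowned hyperbolic surfaces. On the complex plane we obtain a parametrization of convex polygons in projective space of any dimension by polynomial differentials.
\end{abstract}

\maketitle

\section{Introduction}

Harmonic maps from a fixed closed Riemann surface identify Teichm\"uller space with a space of holomorphic quadratic differentials \cite{Wolf}. This fact has been extended in two directions. Hitchin \cite{Hit} replaced $\mathrm{PSL}_2(\R)$ by any split real simple group, using differentials of higher degree. His representations are the \emph{positive} ones \cite{Lab,FG}. Gupta \cite{Gup} kept the group and allowed poles of order at least three. Quadratic differentials with given principal parts then parametrize the crowned hyperbolic surfaces with matching metric residues. He suggested that there should be an analogue in higher rank, and in this paper we prove one.

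Let $G$ be a split real simple group of adjoint type and rank $r$, with symmetric space $\Y$ and basic invariant polynomials $I=(I_1,\dots,I_r)$. Let $X$ be a closed Riemann surface, $D\subset X$ a non-empty finite set, and $\Sigma=X\setminus D$. An equivariant harmonic map $h:\widetilde\Sigma\to\Y$ has holomorphic differentials $I(\partial h)$, the first of which is the Hopf differential.

A \emph{principal part} at a puncture is a polar part $da+c\,dz/z$, possibly multivalued, with values in a Cartan subalgebra, such that no root vanishes identically on $a$. In rank one this is a pole of order at least three. It is \emph{isoclinic of slope $k$} if all roots have a pole of the same order $k$ on $a$. We fix a collection $\PP$ of principal parts, one at each puncture, and assume:
\begin{itemize}
\item[$(*)$] either $\chi(\Sigma)<0$; or all the principal parts are isoclinic, with slope $k>1$ if $\Sigma=\C$.
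\end{itemize}
Let $Q(\PP)$ be the space of tuples of differentials with these principal parts.

The role of a crowned surface is played by a \emph{crowned local system} $(\rho,F)$. This is a representation $\rho:\pi_1\Sigma\to G$ together with one flag for each Stokes sector. Adjacent flags are in the relative position dictated by $a$, and the whole is a limit of positive configurations in the sense of Fock and Goncharov. Let $\T(\PP)$ be the space of those whose metric residues are compatible with $\PP$. (See \S2 for the definitions.)

\begin{thm}[Existence]\label{thm1}
For every $(\rho,F)\in\T(\PP)$ there is a unique $\rho$-equivariant harmonic map $h:\widetilde\Sigma\to\Y$ asymptotic to $(F,\PP)$. Its Higgs bundle lies in the Hitchin section, and $I(\partial h)\in Q(\PP)$.
\end{thm}

\begin{thm}[Parametrization]\label{thm2}
The resulting map $\T(\PP)\to Q(\PP)$ is a homeomorphism. In particular, the Stokes data that arise from the Hitchin section over $Q(\PP)$ are exactly the crowned local systems in $\T(\PP)$.
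\end{thm}

For $G=\mathrm{PGL}_2(\R)$ these are the two spaces of \cite{Gup}. The following special case concerns the plane. A labelled polygon in $\R\mathrm P^{N-1}$ is \emph{convex} if its vertices lift to vectors all of whose ordered $N\times N$ minors are positive.

\begin{cor}[Polygons]\label{poly}
Let $N\ge2$ and $d\ge1$ be coprime. Consider the characteristic polynomials $\lambda^N+q_2(z)\lambda^{N-2}+\dots+q_N(z)+z^d$, where $q_j$ is a polynomial of degree less than $(j-1)d/N-1$. Harmonic maps from $\C$ identify this affine space homeomorphically with the space of convex $(N+d)$-gons in $\R\mathrm P^{N-1}$ modulo $\mathrm{PGL}_N(\R)$.
\end{cor}

\textit{Remark.} Negative Euler characteristic is the standing assumption of \cite{Gup}, and under it we impose no condition on the slopes. We do not settle the case of several slopes on $\C$ or $\C^*$. Nor do we treat poles at which some root vanishes on $a$, which correspond in rank one to poles of order at most two.

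\medskip

Here is the closest earlier work. In rank one, Allegretti \cite{All} added poles of low order to Gupta's theorem, and Gupta and Sau \cite{GS} treated framed representations in $\mathrm{PSL}_2(\C)$.

In rank two, Dumas and Wolf \cite{DW} matched polynomial cubic differentials with convex polygons in $\R\mathrm P^2$, and Nie \cite{Nie} described the ends of convex projective surfaces at poles of a cubic differential. Tamburelli and Wolf \cite{TW} matched polynomial quartic differentials with a component of a space of light-like polygons. These works concern conformal maps, and they do not fix the principal part. Question A of \cite{TW} asks for the existence of harmonic maps with polynomial differentials in any rank, and for a description of their images. Theorem \ref{thm2} describes the asymptotics in the isoclinic case. The affine space of Corollary \ref{poly} appears in \cite{DN}, and the Stokes data of radial Toda solutions are computed in \cite{GIL}.

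The wild nonabelian Hodge correspondence \cite{Sab,BB,Moc} produces harmonic metrics in great generality, but does not say which Stokes data come from the Hitchin section. For $\mathrm{SL}_N$, the existence and uniqueness of the real harmonic metric used here are due to Li and Mochizuki \cite{LM}. Our decoupling estimate is a version of those in \cite{Moc,LM,MS,SS}. We describe Stokes data by flags as in \cite{STWZ}, and we use a case of the collar lemma of \cite{LZ,BGLPW}.

\medskip

\textit{Strategy of the proof.} We construct the inverse map, from differentials to Stokes data, and conclude by Invariance of Domain, as in \cite{Wolf,Gup}. The main difficulty is positivity, since a general principal part cannot be deformed to a Fuchsian one while keeping its Stokes pattern. We multiply the eigenvalues of the Higgs field by $(1-f/R)^{-2}$, for a suitable meromorphic function $f$. This removes the original poles and places a double pole far out in every Stokes sector. Double poles can be deformed to the Fuchsian locus, so their flags are positive. As $R\to\infty$ these flags converge to the original Stokes flags.

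\section{Preliminaries}

Let $\fg$ be a split real simple Lie algebra, and $G$ the group of real points of its adjoint group $G_\C$. Fix Chevalley generators $e_{\pm i}$. They determine a Cartan decomposition $\fg=\fk\oplus\fp$, a Cartan subalgebra $\fa\subset\fp$ with open chamber $\fa^+$ and simple roots $\alpha_i$, a torus $T\supset T_{>0}=\exp\fa$, a Borel subgroup $B=TU^+$, and the opposite unipotent group $U$. The Weyl group $W$ has generators $s_i$ and longest element $w_\circ$. Real and imaginary parts in $\ft=\fa\otimes\C$ refer to $\fa$. The degrees of the $I_j$ are $2=d_1\le\dots\le d_r$.

We write $\Y=G/K$, with base point $o$ and tangent space $\fp$. A \emph{flag} is a point of $G/B$, that is, a Weyl chamber at infinity of $\Y$. The pair $(gB,g'B)$ has \emph{relative position} $v\in W$ if $g^{-1}g'\in BvB$. It is \emph{transverse}, written $\tv$, if $v=w_\circ$. The letters $C,\kappa$ denote positive constants, and $O(z^\infty)$ denotes decay faster than every power of $|z|$.

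\subsection{Principal parts}

\begin{defn}[Principal part]
Let $z$ be a coordinate at $p\in D$. A \emph{principal part} is a form $P=da+c\,dz/z$, with $a\in z^{-1/N}\ft[z^{-1/N}]$ and $c\in\ft$, such that $\alpha(a)\ne0$ for each root $\alpha$, and
\[
a(e^{2\pi i}z)=w\,a(z),\qquad wc=c
\]
for some $w\in W$. Let $k_\alpha>0$ be the order of the pole of $\alpha(a)$, and put $\ell_p=\sum_\alpha k_\alpha$, summed over all roots.

Let $q=(q_1,\dots,q_r)$, where $q_j$ is a holomorphic $d_j$-differential on $\Sigma$. It \emph{has principal part $P$} at $p$ if $q=I(\lambda)$ near $p$, where $\lambda$ is a $\ft$-valued $1$-form with $\lambda(e^{2\pi i}z)=w\lambda(z)$, and $\lambda-P$ is a holomorphic form in the variable $z^{1/N}$.
\end{defn}

It is convenient to let the imaginary parts $\im c$ vary. Let $Q$ be the union of the spaces $Q(\PP')$, over all $\PP'$ with the same $a$ and $\re c$ as $\PP$. Put
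\[
\mathbf d=-\chi(\Sigma)\dim G+\sum_{p\in D}\ell_p .
\]

\begin{lem}\label{base}
The set $Q$ is a non-empty closed subset of a finite-dimensional vector space, and is a manifold of dimension $\mathbf d$. Locally in $Q$, the form $\lambda$ is defined on a fixed punctured disc, and $z(\lambda-da)/dz$ varies continuously in the uniform norm.
\end{lem}

\begin{proof}
\textit{Step 1.} The pole orders are bounded on $Q$. Let $q^\nu\in Q$ converge to $q$. The discriminants $\prod_\alpha\alpha(\lambda^\nu)$ converge and have the same leading term, so they have no zeros in some fixed punctured disc. There $z(\lambda^\nu-da)/dz$ is holomorphic in $z^{1/N}$, and it is uniformly bounded by the maximum principle. Any subsequential limit gives a form with irregular part $da$ and invariants $q$, and there is only one such form. This proves closedness and the last assertion.

\textit{Step 2.} For $y\in\ft$ put $\delta(y)=\min_\alpha|\alpha(y)|$. We construct $W$-equivariant vector fields $Y_j$, holomorphic on $\{\delta>0\}$, with
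\[
dI_l(Y_j)=\delta_{jl}\quad(l\le j),\qquad |Y_j(y)|\le C\,\delta(y)^{1-d_j}.
\]
Fix $0\ne v\in\ft$. The derivatives $\partial_vI_l$ are linearly independent in the coinvariant algebra \cite{Sol}. The divided difference operators of length $n$ span the dual of its part of degree $n$ \cite{BGG}. So some combination $\mathscr D$ of such operators, of length $d_j-1$, satisfies $\mathscr D(\partial_vI_l)=\delta_{jl}$ for $l\le j$. It has the form $\mathscr Df(y)=\sum_{u\in W}c_u(y)f(uy)$, with $|c_u|\le C\delta^{1-d_j}$. Take $Y_j$ to be the $W$-average of the field $\sum_u c_u(y)u^{-1}v$.

\textit{Step 3.} Write $\lambda=y\,dz/z$, so that $\delta(y)\to\infty$ at the punctures. Let $\mathcal M_j=K_X^{d_j}(d_jD)$ if $\Sigma\ne\C$, and $\mathcal M_j=K_X^{d_j}((2d_j-1)D)$ if $\Sigma=\C$. By degree, $H^1(\mathcal M_j)=0$. If $b\,(dz/z)^{d_j}$ is a local section of $\mathcal M_j$, then $b\,Y_j(y)\to0$ at $p$. For $\Sigma=\C$ this uses $k>1$.

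Start with $\lambda=P$ at each puncture. For $j=1,\dots,r$ in turn, use $H^1(\mathcal M_j)=0$ to find a global $q_j$ such that each $q_j-I_j(\lambda)=b\,(dz/z)^{d_j}$ is a local section of $\mathcal M_j$. Then move $y$ by the time-one flow of $bY_j$. This changes $y$ by $o(1)$, fixes $I_l(\lambda)$ for $l<j$, and makes $I_j(\lambda)=q_j$. At the end we have $q\in Q(\PP)$.

\textit{Step 4.} Fix $q\in Q$. Let $\LL$ be the locally free sheaf that equals $\bigoplus K_X^{d_j}$ on $\Sigma$ and, near $p$, consists of the sections $dI_\lambda(\epsilon\,dz/z)$, where $\epsilon$ is holomorphic in $z^{1/N}$ and $\epsilon(e^{2\pi i}z)=w\epsilon(z)$. Let $\LL_0\subset\LL$ be given by $\epsilon(0)=0$. Filter $\LL_0$ by the vanishing of the first components. Taking $\epsilon=bY_j(y)$ shows that the $j$-th graded line bundle contains $\mathcal M_j$. Hence $H^1(\LL_0)=H^1(\LL)=0$.

Put $r_p=\dim\fa^w$. The determinant of $dI$ is a multiple of $\prod_{\alpha>0}\alpha$, which has a pole of order $\ell_p/2$ on $y$. The sections $\epsilon$ have a basis $z^{t_i}v_i$, where $0\le t_i<1$ and $wv_i=e^{2\pi it_i}v_i$. As $w$ is real, $\sum t_i=(r-r_p)/2$. Therefore
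\[
\deg\LL=-\chi(\Sigma)\sum_j d_j+\tfrac12\sum_p(\ell_p-r+r_p).
\]
Since $\sum(2d_j-1)=\dim G$, Riemann--Roch gives $2h^0(\LL)=\mathbf d+\sum r_p$.

Cover $X$ by small discs around $D$ and the complement of smaller ones. Consider bounded holomorphic $\epsilon$ on the discs and $q'$ on the complement. The equation $q'=I(\lambda+\epsilon\,dz/z)$ on the overlaps is a holomorphic equation in Banach spaces. Its linearization at $(q,0)$ is the \v Cech differential of $\LL$, which is onto. So the nearby solutions form a manifold with tangent space $H^0(\LL)$. On it, $\epsilon\mapsto(\epsilon(0))_p\in\bigoplus_p\ft^w$ is a submersion, because $H^1(\LL_0)=0$. By Step 1, the locus $\re\epsilon(0)=0$ is a neighborhood of $q$ in $Q$.
\end{proof}

\subsection{Positive flags}

Put $x_i(t)=\exp(te_{-i})$, $E_-=B$ and $E_+=w_\circ B$. The group $U$ fixes $E_+$ and acts simply transitively on the flags transverse to it. Let $\psi_i:U\to\R$ be the homomorphism with $\psi_i(x_j(t))=\delta_{ij}t$. We use the following facts \cite{Lus,FZ}.
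\begin{itemize}
\item For a reduced word $v=s_{i_1}\cdots s_{i_l}$, the product $x_{i_1}(t_1)\cdots x_{i_l}(t_l)$ is a homeomorphism from $\R_{>0}^l$ onto a set $U_v\subset BvB$ that depends only on $v$.
\item $U_{\ge0}=\bigsqcup U_v$ is a closed semigroup, on which $\sum\psi_i$ is proper. A product of factors $x_i(t)$ with $t>0$ lies in $U_{>0}:=U_{w_\circ}$ exactly when its word has a reduced word for $w_\circ$ as a subword.
\item If $u\in U_{>0}$, then $uE_-$ is transverse to every flag fixed by $T$.
\end{itemize}
A tuple of flags is \emph{positive} if it is a $G$-translate of
\begin{equation}\label{chart}
(E_+,\,E_-,\,u_1E_-,\,\dots,\,u_1\cdots u_nE_-)
\end{equation}
with all $u_j\in U_{>0}$. This property passes to subtuples and is invariant under dihedral permutations \cite{FG}. A tuple is \emph{nonnegative} if it is a limit of positive tuples. The same terms apply to a cyclically ordered family when they apply to all its finite subfamilies.

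\begin{lem}\label{charts}
Let $(A,A_0,\dots,A_n)$ be nonnegative, with $A_0\tv A$ and $A_n\tv A$. Then it is a translate of \eqref{chart} with all $u_j\in U_{\ge0}$. Consequently every $A_j$ is transverse to $A$, and $A_j\tv A_l$ implies $A_{j'}\tv A_{l'}$ for $j'\le j<l\le l'$. A nonnegative tuple of pairwise transverse flags is positive.
\end{lem}

\begin{proof}
Translate the approximating tuples by a convergent sequence so that they begin with $(E_+,E_-)$. The stabilizer of this pair is $T$, and $T_{>0}$ normalizes $U_{>0}$. So, along a subsequence and after one further translation, they have the form \eqref{chart}. The products $u_1^\nu\cdots u_n^\nu$ converge, since $A_n\tv A$. Hence the $\psi_i(u_j^\nu)$ are bounded, and the $u_j^\nu$ subconverge in $U_{\ge0}$. The rest follows from the facts above.
\end{proof}

The lemma extends to infinite families, since $T/T_{>0}$ is finite.

A flag determines a line in the $i$-th fundamental representation of $\fg$, and one in its dual. Let $\langle A,A'\rangle_i$ be the absolute value of the pairing of unit vectors on the first line of $A$ and the second line of $A'$. Then $A\tv A'$ exactly when all these numbers are non-zero. The cross ratio
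\[
\crr_i(A_1,A_2,A_3,A_4)=\frac{\langle A_3,A_1\rangle_i\,\langle A_2,A_4\rangle_i}{\langle A_2,A_1\rangle_i\,\langle A_3,A_4\rangle_i}
\]
is $G$-invariant. It is multiplicative under subdivision of either of the arcs $[A_2,A_3]$ and $[A_4,A_1]$. The next lemma is a case of the inequalities in \cite{BGLPW}, and we give a short proof.

\begin{lem}\label{cross}
If $u,u'\in U_{>0}$, then $\crr_i(E_+,E_-,uE_-,uu'E_-)\ge\psi_i(uu')/\psi_i(u')>1$. Hence, if $(A_1,A_2,A_3,A_4)$ is nonnegative with $A_1\tv A_2$ and $A_3\tv A_4$, then $A_1\tv A_3$.
\end{lem}

\begin{proof}
Let $\Delta(u)=|\langle\mathsf v,u\mathsf v^*\rangle|$, where $\mathsf v,\mathsf v^*$ are highest weight vectors of the representation and its dual. The cross ratio is $\Delta(uu')/\Delta(u')$, so it suffices to treat $u=x_j(t)$. If $j\ne i$, neither $\Delta$ nor $\psi_i$ changes. If $j=i$, write $u'=x_i(b)u''$ with $u''\in U_{s_iw_\circ}$ and $0<b\le\psi_i(u')$. The function $s\mapsto\langle\mathsf v,x_i(s)u''\mathsf v^*\rangle$ is affine and vanishes at $s=0$. So the ratio is $1+t/b\ge1+t/\psi_i(u')$. For the last assertion, clear denominators in $\crr_i\ge1$ and pass to the limit.
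\end{proof}

We call $M\in G$ \emph{loxodromic} if it is conjugate to $\exp(-\xi)$ with $\xi\in\fa^+$, and we put $\gap_i(M)=\alpha_i(\xi)$. It has transverse attracting and repelling flags $M^\pm$, which vary continuously with $M$. For $M=\exp(-\xi)$ these are $E_\pm$, and $\psi_i(MuM^{-1})=e^{\gap_i(M)}\psi_i(u)$.

\begin{lem}[Crowns]\label{crown}
Let $(A,A',(F_j)_{j\in\mathbb Z},A'')$ be nonnegative, with $A'\tv A$ and $A''\tv A$. Suppose that $MF_j=F_{j+n}$ for some $n\ge1$, and that every $s_i$ occurs in one of the relative positions $v_j$ of $(F_{j-1},F_j)$. Then $M$ is loxodromic and $F_j\to M^\pm$ as $j\to\pm\infty$. After a translation, $M^\pm=E_\pm$ and
\begin{equation}\label{crowneq}
F_j=(\cdots u_{j-1}u_j)E_-,\qquad u_j\in U_{v_j},\qquad u_{j+n}=Mu_jM^{-1},
\end{equation}
where the infinite product lies in $U_{>0}$.
\end{lem}

\begin{proof}
In the chart of Lemma \ref{charts} we have $F_j=b_jE_-$, with $b_{j-1}^{-1}b_j\in U_{v_j}$ and with $\psi_i(b_j)$ monotone and bounded. So the limits $F^\pm$ exist. The $v_j$ are periodic, so every long product of increments lies in $U_{>0}$. Hence $F^\pm$ are transverse to each other and to every $F_j$. Now apply Lemma \ref{charts} to $(F^+,F^-,(F_j))$ to obtain \eqref{crowneq}. The element $M$ fixes $E_\pm$, so it lies in $T$. It strictly increases each of the positive numbers $\psi_i(\cdots u_{j-1}u_j)$, so it is loxodromic with $M^\pm=E_\pm$.
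\end{proof}

\subsection{Crowned local systems}

A \emph{Stokes direction} at $p$ is one in which the leading term of some $\alpha(a)$ is purely imaginary. These directions cut the universal cover of the circle into \emph{Stokes intervals} $J_j$, $j\in\mathbb Z$, with $n=n_p$ of them in each turn. Along a ray in $J_j$, the vector $\re a$ eventually lies in a fixed chamber $w_j\fa^+$. We have $w_{j+n}=ww_j$, so $v_j=w_{j-1}^{-1}w_j$ is periodic. The length of $v_j$ is the number of walls crossed, so the lengths of $v_1,\dots,v_n$ add up to $\ell_p$. Every root changes sign, and hence every $s_i$ occurs in some $v_j$.

Let $\V$ be the set of all lifts of Stokes intervals to $\widetilde\Sigma$. It is cyclically ordered, and $\Gamma=\pi_1\Sigma$ acts on it. For $\Sigma=\C$ it is finite. Otherwise we identify it with the set of ideal vertices of the universal cover of a crowned hyperbolic surface having $n_p$ boundary cusps at $p$. The intervals over one lifted puncture form a \emph{boundary line}, which the peripheral element $\gamma_p$ shifts by $n$.

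A \emph{framed local system} is a representation $\rho:\Gamma\to G$ with an equivariant map $F:\V\to G/B$. It is \emph{positive} if the family $F$ is. Fock and Goncharov \cite{FG} show that this is an open condition, and that the positive ones form a cell modulo $G$. For $\chi(\Sigma)<0$ the same is true with $\V$ replaced by the set of lifted punctures. We denote that cell by $\mathcal X^+$. Its dimension is $-\chi(\Sigma)\dim G$.

\begin{defn}[Crowned local system]\label{crowned}
A framed local system is \emph{crowned} if
\begin{itemize}
\item[(a)] on each boundary line, $(F_{j-1},F_j)$ has relative position $v_j$; and
\item[(b)] it is a limit of positive framed local systems.
\end{itemize}
Let $\T$ be the space of these modulo $G$.
\end{defn}

For an isoclinic pole, each root changes sign exactly once in an angle $\pi/k$. So (a) implies that flags at angle $\pi/k$ are transverse.

Assume (a) and put $M=\rho(\gamma_p)$. Choose $g_j\in G$ with $F_{j-1}=g_jw_{j-1}B$ and $F_j=g_jw_jB$. Adjusting them by $T$, we can arrange that
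\begin{equation}\label{frames}
g_j^{-1}g_{j+1}\in w_jU^+w_j^{-1},\qquad g_{j+n}=Mg_j\mu^{-1},
\end{equation}
where $\mu$ is a lift of $w$ to the normalizer of $T$. Other choices conjugate $\mu$ by $T$. So we can arrange that $\mu=\exp(L)\dot w$, with $\dot w\in K$ and $L\in\fa^w$, and then $L$ is independent of all choices.

\begin{defn}[Metric residue]
The vector $L$ is the \emph{metric residue} at $p$. It is \emph{compatible} with $P$ if $L=-4\pi\im c$. The subspace $\T(\PP)\subset\T$ is defined by compatibility at each puncture.
\end{defn}

\begin{prop}\label{teich}
There is a closed embedding of $\T$ in a connected manifold of dimension $\mathbf d$. If $\Sigma\ne\C$, every boundary line has the form \eqref{crowneq}.
\end{prop}

\begin{proof}
\textit{The case $\chi(\Sigma)<0$.} Consider first a positive framed local system and $1\ne\gamma\in\Gamma$. Apply Lemma \ref{crown} to a $\gamma$-orbit in $\V$ and three vertices across the axis. It shows that $\rho(\gamma)$ is loxodromic, and that $F$ extends to the fixed points $\gamma^\pm$ by $\rho(\gamma)^\pm$. Vertices accumulate at $\gamma^\pm$ from both sides, so the extension to all fixed points is positive by Lemma \ref{charts}.

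Choose $\gamma,\eta\in\Gamma$ whose axes cross, and put $x=\gamma\eta^+$. For large $l$, depending only on $\gamma$ and $\eta$, the arcs $[\gamma^-,\eta^+]$ and $[x,\gamma^+]$ lie in the disjoint arcs $[\eta^-,\eta^+]$ and $[x,\eta^{-l}x]$. Omitting $F$ from the notation, Lemma \ref{cross} gives
\[
\frac1{1-e^{-\gap_i\rho(\gamma)}}\le\crr_i(\gamma^+,\gamma^-,\eta^+,x)\le\crr_i(\eta^{-l}x,\eta^-,\eta^+,x).
\]
The right side is the $l$-th power of the ratio of the extreme eigenvalues of $\rho(\eta)$ in the $i$-th fundamental representation. So the gaps of $\rho(\gamma)$ stay bounded below along any convergent sequence of positive framed local systems.

Now let $(\rho,F)$ be crowned. It follows that $\rho(\gamma)$ is loxodromic, and that $F$ extends nonnegatively to the fixed points of the conjugates of $\gamma$. Any open arc meeting the limit set of $\Gamma$ contains the endpoints of three such axes, one pair after another. By Lemma \ref{cross}, it therefore contains three points with flags $A'',A,A'$, in this order, where $A'$ and $A''$ are transverse to $A$. So Lemma \ref{crown} applies to every boundary line.

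The attracting flags of two different boundary lines are transverse. To see this, choose $A'',A,A'$ in one of the arcs between them, note that the other arc contains a transverse pair, and use Lemma \ref{charts}. These flags therefore define a point of $\mathcal X^+$, the \emph{core}. It lies in the open set where each peripheral element is loxodromic and is framed by its attracting flag. Positive framed local systems on $\V$ also have cores, and these form a connected subset of this open set. By (b), all cores lie in a single component $\mathcal C$ of it.

For each $p$, fix a boundary line over $p$ and a second lifted puncture. Given a point of $\mathcal C$, let $A$ be the flag at the second puncture. There is a unique translation after which $M^\pm=E_\pm$ and $A=uE_-$ with all $\psi_i(u)=-1$. Indeed, positivity of $(M^+,A,MA)$ forces $\psi_i(u)\ne0$. For a crowned local system, Lemma \ref{charts} applied to $(M^+,A,M^-,F_j)$ shows that \eqref{crowneq} holds in this normalization. We obtain a continuous map
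\[
\T\longrightarrow\mathcal C\times\prod_p\prod_{j=1}^{n_p}U_{v_j}.
\]
Conversely, \eqref{crowneq} builds a framed local system satisfying (a) from any point of the right side, continuously, and it recovers $(\rho,F)$. Since (b) is a closed condition, the map is a closed embedding.

\textit{The case $\Sigma=\C^*$.} Both poles are isoclinic, so each boundary line supplies flags $A'',A,A'$ for the other. The first line has the form \eqref{crowneq}. By Lemmas \ref{crown} and \ref{charts}, the second is then $F'_j=(u'_{j+1}u'_{j+2}\cdots)^{-1}E_-$, with $u'_j\in U_{v'_j}$ and $u'_{j+n'}=M^{-1}u'_jM$. The coordinates are $M$ and one period of the $u_j$ and of the $u'_j$. We remove the remaining action of $T_{>0}$ by requiring $\psi_i(u_1\cdots u_n)=1$, and conclude as before.

\textit{The case $\Sigma=\C$.} Let $n'$ be the number of Stokes directions in an angle $\pi/k$. Both $F_{n'}$ and $F_{n-n'}$ are transverse to $F_0=F_n$. By Lemma \ref{charts} we may assume that
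\begin{equation}\label{plane}
F_0=E_+,\qquad F_j=u_{n'+1}\cdots u_jE_-\quad(n'\le j\le n-n'),\qquad u_j\in U_{v_j}.
\end{equation}
The other flags lie on minimal galleries between transverse flags, so they are determined by these, continuously.

We claim that every $s_i$ occurs in one of $v_{n'+1},\dots,v_{n-n'}$. Let $a_0$ be the leading coefficient of $a$, and $N_0$ the denominator of $k$. Some power $w'$ of $w$ satisfies $w'a_0=e^{2\pi i/N_0}a_0$. The chambers in question are those of $\re(e^{it}a_0)$, for $t$ in a closed interval of length $2\pi(k-1)\ge2\pi/N_0$ with generic endpoints. Suppose $s_i$ does not occur. Then a single weight $\omega$, in the orbit of the $i$-th fundamental weight, is the unique maximizer of $\re\langle\omega,e^{it}a_0\rangle$ in that orbit for all generic $t$ in the interval. The maximum is positive. If $N_0=1$, comparing $t$ with $t+\pi$ gives a contradiction. If $N_0>1$, uniqueness gives $w'\omega=\omega$, so that $\langle\omega,a_0\rangle=0$, again a contradiction.

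So we can normalize by $\psi_i(u_{n'+1}\cdots u_{n-n'})=1$. The coordinates then range over a product of open simplices, of dimension $\ell_p-2\dim U-r=\mathbf d$.
\end{proof}

We regard unit vectors of $\fa$ as points at infinity of the standard flat. By the Bruhat decomposition, each $\zeta\in\partial_\infty\Y$ lies in $g_jw_jU^+w_j^{-1}\cdot\zeta_j$ for a unique unit vector $\zeta_j\in\fa$. The vector $w_j^{-1}\zeta_j$ is the position of $\zeta$ relative to the chamber $F_j$.

\begin{lem}\label{irred}
If $(\rho,F)$ is crowned and $\rho$ fixes $\zeta$, then $\zeta_j$ is not constant along any boundary line.
\end{lem}

\begin{proof}
Suppose that $\zeta_j=\xi$ for all $j$. Every root takes both signs on the chambers $w_j\fa^+$. It therefore suffices to show that the vectors $w_j^{-1}\xi$ are all antidominant, or all dominant, since this forces $\xi=0$.

If $\Sigma\ne\C$, use \eqref{crowneq}. As $M$ fixes $\zeta$, this point lies in the closure of a chamber fixed by $T$. That chamber is transverse to every $F_j$, so every $w_j^{-1}\xi$ is antidominant.

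If $\Sigma=\C$, use \eqref{plane} and write $F_{n-n'}=uE_-$. The positions of $\zeta$ relative to $E_+$ and $E_-$ differ by $w_\circ$, so $\zeta$ lies in their common apartment. The same holds for $E_+$ and $uE_-$, and hence $u\zeta=\zeta$. Since all $\psi_i(u)>0$, this forces $\zeta$ to lie in the closure of $E_+=F_0$. The choice of the initial index was arbitrary, so every $w_j^{-1}\xi$ is dominant.
\end{proof}

\subsection{Harmonic maps and the Hitchin section}

Let $m,h$ be maps from a surface to $\Y$, with $h$ harmonic. Let $\xi$ be the vector field along $m$ with $\exp_m\xi=h$, and let $\tau(m)$ be the tension field. The second variation formula gives
\begin{equation}\label{second}
\tfrac12\Delta|\xi|^2=\mathcal H-\langle\xi,\tau(m)\rangle,\qquad\Delta|\xi|\ge-|\tau(m)|.
\end{equation}
Here $\mathcal H=\int_0^1(|J'|^2+|[\xi,J]|^2)$, where $J$ is the Jacobi field joining $dm$ to $dh$. Diagonalizing $(\ad\xi)^2$ shows that
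\begin{equation}\label{hess}
\mathcal H\ge(|dh|-|dm|)^2,\qquad \mathcal H\ge\langle\ad\xi\,\tanh(\ad\xi)\,dm,dm\rangle .
\end{equation}

We recall the Hitchin section \cite{Hit}. Grade $\fg_\C=\bigoplus\fg_l$ by height, and let $\mathcal E$ be the $G_\C$-bundle with $\ad\mathcal E=\bigoplus\fg_l\otimes K_X^l$. Its Higgs field is $\theta=\sum e_{-i}+\sum q_j\hat e_j$. The $\hat e_j\in\fg_{d_j-1}$ span Kostant's slice, and we normalize $I$ so that $I(\theta)=q$. There is an involution $\sigma$ of $\ad\mathcal E$, independent of $q$, with $\sigma\theta=-\theta$. It is fibrewise conjugate to the complexified Cartan involution of $\fg$.

A metric, that is, a field of compact real forms of $\ad\mathcal E$, is \emph{compatible} if it is $\sigma$-invariant. A compatible solution of Hitchin's equation is called a \emph{compatible harmonic metric}. It gives a representation $\rho:\Gamma\to G$ and an equivariant harmonic map $h$ with $I(\partial h)=q$. A \emph{frame} of $h$ is a local lift $g$ to $G$. The flat connection is then $g^{-1}dg$.

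\subsection{Geometric estimates}

Suppose that $q=I(y\,dz)$ on a disc, with $y$ regular. There is a holomorphic trivialization in which $\theta=y\,dz$ and $\sigma$ is the standard involution. It is unique up to the finite group $N_K(\fa)$. The standard metric $h_0$ in this trivialization is compatible and harmonic. Any other compatible metric has the form $H=e^\xi$ with $\xi\in i\fk$.

\begin{prop}[Decoupling]\label{dec}
Suppose that $|\alpha(y)|\ge\delta$ for all roots and $|y|\le\Lambda$, on a disc of radius $\varrho$, with $\delta\varrho\ge C$. If $e^\xi$ is a compatible harmonic metric, then $|\nabla^l\xi|\le C_l\Lambda^le^{-\kappa\delta\varrho}$ at the center. Consequently $h$ has a frame with
\[
g^{-1}dg=2\re(y\,dz)+\varepsilon,\qquad |\nabla^l\varepsilon|\le C_l\Lambda^{l+1}e^{-\kappa\delta\varrho}
\]
there. The constants depend only on $\fg$ and $l$.
\end{prop}

\begin{proof}
Hitchin's equation reads $\partial_{\bar z}(H^{-1}H_z)=[y,H^{-1}y^*H]$. Choose a Cartan subalgebra containing $\xi$ and stable under the standard compact conjugation, and a system of simple roots for which $\xi$ is dominant. Let $y_\beta$ be the root components of $y$. Since $[y,y^*]=0$, we have
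\begin{equation}\label{normal}
\textstyle\sum_\beta\beta(\xi')|y_\beta|^2=0\qquad\text{for all $\xi'$ in this Cartan subalgebra.}
\end{equation}
Pair the equation with $\xi$. We have $\langle\xi,H^{-1}H_z\rangle=\frac12(|\xi|^2)_z$ and $\langle\xi_{\bar z},H^{-1}H_z\rangle\ge0$. With \eqref{normal}, this gives
\[
\tfrac12(|\xi|^2)_{z\bar z}\ge\textstyle\sum_\beta\beta(\xi)\big(e^{\beta(\xi)}-1\big)|y_\beta|^2 ,
\]
and all the terms on the right are nonnegative.

Where $\xi\ne0$, let $\xi'$ be the sum of the fundamental coweights of those simple roots that are largest on $\xi$. It is canonically determined by $\xi$, so it is fixed by $\sigma$ and is therefore orthogonal to $\ft$. Hence
\[
\textstyle\sum_\beta\beta(\xi')^2|y_\beta|^2=|[y,\xi']|^2\ge\delta^2|\xi'|^2 .
\]
By \eqref{normal}, $\sum_{\beta(\xi')>0}|y_\beta|^2\ge\kappa\delta^2$. The roots in this last sum satisfy $\beta(\xi)\ge\kappa|\xi|$. So $u=|\xi|^2$ satisfies
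\[
\Delta u\ge\kappa\delta^2(u+u^2).
\]

The quadratic term gives the Keller--Osserman bound $u\le C(\delta\varrho)^{-2}$ on the disc of radius $\varrho/2$. The linear term then gives $u\le Ce^{-\kappa\delta\varrho}$ on the disc of radius $\varrho/4$. After rescaling a disc of radius $1/\Lambda$ to unit size, we have $|\Delta H|\le C(|\nabla H|^2+|H-1|)$, with $H-1$ uniformly small. Interior estimates now bound the derivatives. Finally, the gauge transformation $e^{-\xi/2}$ takes values in $K_\C$ and makes the metric standard. It gives the required frame.
\end{proof}

\section{Asymptotic model maps}

In this section $q$ has a principal part at each puncture, and $(*)$ is not needed. Proposition \ref{dec} applies on the disc of radius $|z|/2$ about a point $z$ near $p$. There $\delta\varrho\ge\kappa|z|^{-\min k_\alpha}$, while $\Lambda$ grows polynomially. So all its error terms are $O(z^\infty)$.

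\subsection{Existence}

\begin{prop}\label{exist}
There is a unique compatible harmonic metric $h_q$. Suppose that tuples $q^\nu$, defined on open sets exhausting $\Sigma$, converge locally uniformly to $q$. Then any compatible harmonic metrics $h^\nu$ for them converge to $h_q$ in $C^\infty_{\mathrm{loc}}$.
\end{prop}

\begin{proof}
On a compact subsurface with boundary, Hitchin's equation has a solution with any given boundary metric \cite{Don}. Donaldson's heat flow on $\ad\mathcal E$ is tangent to the closed, totally geodesic subbundle of compatible metrics. So compatible boundary values give a compatible solution. Solve this problem on an exhaustion of $\Sigma$.

For two solutions $h,h'$, the function $\log\tr(h^{-1}h')$ is subharmonic \cite[Lemma 3.1]{Sim}. On a small circle about a puncture, both are close to $h_0$ by Proposition \ref{dec}. Hence the solutions form a Cauchy sequence on compact sets, and by interior estimates they converge smoothly.

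For the second assertion, $h_q$ solves the equation for $q^\nu$ up to an error that tends to zero on compact sets. The same lemma of \cite{Sim} gives $\Delta\log\tr(h_q^{-1}h^\nu)\ge-o(1)$ there, and the argument applies again. Taking $q^\nu=q$ gives uniqueness.
\end{proof}

\subsection{Determining the flags}

Put $\phi_P=2\re(a+c\log z)$. Let $S_j$ be the open sector made of $J_{j-1}$, $J_j$ and the direction between them.

\begin{defn}[Asymptotic map]
An equivariant map $h$ is \emph{asymptotic to} $(F,\PP)$ if, on every closed subsector of every $S_j$, it is within bounded distance of $g_j\exp(\phi_P)o$ near the puncture.
\end{defn}

This depends neither on $\im c$ nor on the choice of $g_j$. Indeed, two choices differ by an element of $T$ and a unipotent element $u$ with $\exp(-\phi_P)\,u\exp(\phi_P)=1+O(z^\infty)$ on these subsectors. Two maps asymptotic to the same $(F,\PP)$ are a bounded distance apart, since finitely many such subsectors cover each end.

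\begin{prop}[Asymptotic models]\label{stokes}
The harmonic map of $h_q$ is asymptotic to $(F,\PP)$ for a framing $F$ that satisfies \textup{(a)} and has metric residues $L=-4\pi\im c$. More precisely, it has a frame with
\begin{equation}\label{asymp}
g=g_j\exp(\phi)\,(1+O(z^\infty)),\qquad g^{-1}dg=d\phi+O(z^\infty)
\end{equation}
on closed subsectors of $S_j$, where $d\phi=2\re\lambda$ and $\phi-\phi_P\to0$.
\end{prop}

\begin{proof}
Take the frame of Proposition \ref{dec}, and pass to a ramified cover of the disc on which $g^{-1}dg$ is single-valued. Let $f=\int\lambda=a+c\log z+o(1)$, so that $\phi=f+\bar f$. The torus-valued function $t=\exp(\bar f-a+\bar c\log z)$ is single-valued. As $\bar a-a\in i\fa$, both $t^{\pm1}$ and their derivatives grow at most polynomially. So the frame $gt^{-1}$ has connection form $\omega_0+\varepsilon$, where
\[
\omega_0=\lambda+da-\bar c\,dz/z
\]
is meromorphic and $\varepsilon$ vanishes to infinite order at $0$.

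Solve $s^{-1}\bar\partial s=\varepsilon^{0,1}$ for a smooth $G_\C$-valued function $s$ near $0$. Its Taylor series $\hat s$ is holomorphic. The frame $gt^{-1}s^{-1}$ is holomorphic, its connection form is meromorphic, and $\hat s$ is a formal gauge equivalence from this form to $\omega_0$.

We now use the asymptotic existence theorem (\cite{Was}; for $G_\C$, see \cite[Appendix A]{Boa}). It says that, on a small sector $S$ about any direction, such a formal equivalence is the asymptotic expansion of a holomorphic one. Undoing the gauge changes gives $g=g_S\exp(\phi)(1+O(z^\infty))$ on $S$, with $g_S\in G_\C$ constant. As $g$ is real, $u=g_S^{-1}\bar g_S$ satisfies $\exp(-\phi)\,u\exp(\phi)=1+O(z^\infty)$ and $\bar u=u^{-1}$. So $u$ is unipotent, and we may replace $g_S$ by the real element $g_Su^{1/2}$.

If $S$ and $S'$ overlap in $J_j$, then in the same way $g_S^{-1}g_{S'}\in w_jU^+w_j^{-1}$. So $F_j=g_Sw_jB$ is well defined. Let $g_j=g_S$, where $S$ contains the direction between $J_{j-1}$ and $J_j$. This gives (a) and \eqref{asymp}. Finally,
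\[
g(e^{2\pi i}z)=Mg(z)\dot w^{-1},\qquad \phi(e^{2\pi i}z)=w\phi(z)-4\pi\im c ,
\]
so \eqref{frames} can be met with $\mu=\exp(-4\pi\im c)\dot w$.
\end{proof}

We write $\Psi(q)$ for the framed local system $(\rho,F)$ so obtained.

\begin{lem}[Model maps]\label{model}
Let $(\rho^\nu,F^\nu)\to(\rho,F)$ be framed local systems satisfying \textup{(a)}. There are equivariant maps $m^\nu\to m$, converging in $C^\infty_{\mathrm{loc}}$, with $m^\nu$ asymptotic to $(F^\nu,\PP)$. Their tension fields are uniformly bounded for a smooth conformal metric on $X$. The map $m$ has a frame satisfying \eqref{asymp}, with $\phi=\phi_P$ for the compatible value of $\im c$.
\end{lem}

\begin{proof}
Choose the elements in \eqref{frames} so that they converge, and let $\im c=-L^\nu/4\pi$. Over $J_j$, use the frame
\[
g_j\exp\big(\vartheta_j\log(g_j^{-1}g_{j+1})\big)\exp(\phi_P),
\]
where $\vartheta_j$ is a function of $\arg z$ that passes from $0$ to $1$ in a compact subinterval of $J_j$, chosen periodically in $j$. These frames fit together, and by \eqref{frames} they define an equivariant map near the puncture. Its tension is $O(z^\infty)$, uniformly in $\nu$, because $\phi_P$ is harmonic. Extend over the compact part by centers of mass and a fixed partition of unity.
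\end{proof}

\subsection{Flags of paths}

Call a path, defined for $t_0\le t<t_1\le\infty$, \emph{regular} if $h$ has a frame along it with
\[
g^{-1}g'=V+\varepsilon,\qquad V\in\fa^+,\qquad|\varepsilon|\le\epsilon_0\beta,\qquad\textstyle\int_{t_0}^{t_1}\beta\,dt=\infty ,
\]
where $\beta=\min_i\alpha_i(V)$ and $\epsilon_0>0$ is a small constant depending on $\fg$. A ray in $J_j$ is regular near the puncture, after $g$ is multiplied by a lift of $w_j$.

\begin{lem}\label{path}
Along a regular path, $g(t)B$ converges to a flag $F$, and
\[
d\big(g(t_0)^{-1}F,\ g(t_0)^{-1}g(t)B\big)\le C\exp\Big(-\tfrac12\int_{t_0}^t\beta\Big).
\]
For a ray in $J_j$ the limit is $F_j$. If the frames and the vectors $V$ along a sequence of regular paths converge locally uniformly to those of a regular path, then the limit flags converge.
\end{lem}

\begin{proof}
For a fixed flag $A$, write $g(t)^{-1}A=\exp(Z)B$ with $Z$ in the Lie algebra of $U$. On the ball $|Z|\le1$ we have $Z'=-[V,Z]+\varepsilon_1(t,Z)$, where $\varepsilon_1$ has $C^1$-norm at most $C|\varepsilon|$. The operator $-\ad V$ is symmetric, with eigenvalues at least $\beta$. For small $\epsilon_0$, the backward flow therefore maps the ball into itself and contracts it at rate at least $\beta/2$. This gives the limit and the estimate. By \eqref{asymp}, the solution for $A=F_j$ tends to $0$ along a ray in $J_j$, so $F=F_j$. The last assertion follows from the estimate at a large fixed $t$.
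\end{proof}

\begin{cor}\label{cont}
The map $\Psi$ is continuous on $Q$.
\end{cor}

\begin{proof}
By Lemma \ref{base} and Proposition \ref{dec}, fixed rays are regular from a fixed radius on, locally uniformly in $q$. Apply Proposition \ref{exist} and Lemma \ref{path}.
\end{proof}

\section{Positivity of the Stokes data}

\subsection{Double poles}

Let $D'\subset X$ have at least three points, with a coordinate $z$ at each. Let $Q'$ be the set of tuples $q\in\bigoplus H^0(K_X^{d_j}(2d_jD'))$ whose leading coefficient at each point of $D'$ is $I(y)$, for some $y$ with $\re y\in\fa^+$. These poles are isoclinic of slope $1$, and the directions $\arg z=0,\pi$ are not Stokes. Let $\V'$ be the set of lifts of these two directions. Each $q\in Q'$ gives a framed local system on $\V'$, in which consecutive flags on each boundary line are transverse.

\begin{prop}\label{double}
This framed local system is positive for every $q\in Q'$.
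\end{prop}

\begin{proof}
The map to the leading coefficients is linear, and it is onto because $H^1(K_X^{d_j}((2d_j-1)D'))=0$. The set of allowed leading coefficients is connected. So $Q'$ is connected. The framed local system varies continuously on $Q'$, as in Corollary \ref{cont}.

Positivity is an open condition. It is also closed here. A limit of positive families is nonnegative, and each of its flags is transverse to both of its neighbors. By Lemma \ref{charts} it is then transverse to all the others, and the family is positive. So it suffices to find one $q\in Q'$ whose family is nonnegative.

Take $q=(q_1,0,\dots,0)\in Q'$. By \cite{WA,TaW}, a holomorphic quadratic differential on the disc is the Hopf differential of an orientation-preserving harmonic embedding $f$ in $\mathbb H^2$ for which $|\partial f|^2$ is a complete metric, and this embedding is unique up to isometry. For the lift of $q_1$, suitably scaled, the embedding is equivariant by uniqueness. Its composition with the principal embedding $\mathbb H^2\to\Y$ comes from a compatible harmonic metric for $q$ \cite{Hit}, so it is the map of $h_q$.

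The images under $f$ of disjoint lifted rays are disjoint, so their ideal endpoints are in weak cyclic order. The flags are the images of these endpoints under the principal curve $t\mapsto\exp(t\sum e_{-i})E_-$. This curve is positive, since $\exp(t\sum e_{-i})\in U_{>0}$ for $t>0$ \cite{Lus}. So the family is nonnegative.
\end{proof}

\subsection{General poles}

\begin{prop}\label{positive}
For any principal parts and any $q\in Q$, the framed local system $\Psi(q)$ is crowned.
\end{prop}

\begin{proof}
Only (b) remains to be proved. Let $f$ be a meromorphic function on $X$ whose polar set is $D$. For large $R_0$, the set $f^{-1}[R_0,\infty)$ consists of equally spaced rays at each puncture, in suitable coordinates. Replace $f$ by a generic constant multiple of a high power. Then no ray has a Stokes direction, every Stokes interval contains a ray, and $f^{-2}\lambda$ is bounded at each puncture. For large $R$, define
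\[
\varphi_R=(1-f/R)^{-2},\qquad q^R_j=\varphi_R^{d_j}q_j,\qquad D'=f^{-1}(R).
\]
The tuple $q^R$ has eigenvalue form $\varphi_R\lambda$. It is holomorphic on $\Sigma'=X\setminus D'$, including at the points of $D$, and it converges to $q$ locally uniformly on $\Sigma$ as $R\to\infty$.

Near a ray, use the coordinate $t=\log f$ and write $\lambda=y\,dt$. There are $k_\pm>0$ such that $|y|\le Ce^{k_+t}$ and $|\alpha(y)|\ge\kappa e^{k_-t}$ within distance $1$ of a large real $t$. On the ray itself, $|\re\alpha(y)|\ge\kappa e^{k_-t}$. In particular $q^R\in Q'$, for the coordinates $\log R-t$ at the points of $D'$.

For real $t<\log R$, put $\varrho=\frac12\min(1,\log R-t)$. On the disc of radius $\varrho$ about $t$, the modulus $|\varphi_R|$ is comparable to $\varrho^{-2}$. At $t$ itself, $\varphi_R$ is \emph{real and positive}. So Proposition \ref{dec} gives a frame of the harmonic map of $q^R$ along the ray, with
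\[
\beta\ge\kappa\varrho^{-2}e^{k_-t},\qquad|\varepsilon|\le C\varrho^{-2}e^{k_+t}\exp(-\kappa e^{k_-t}).
\]
Hence the segment $t_0\le t<\log R$ is a regular path, for some $t_0$ independent of $R$. Its flag is the Stokes flag of $q^R$ in the incoming direction at the new pole. By Proposition \ref{exist} and Lemma \ref{path}, this flag converges as $R\to\infty$ to the Stokes flag of $q$ on the ray. The holonomy on $\Sigma_0=\{|f|\le R_0\}$ converges as well.

The subsurface $\Sigma_0$ is a deformation retract of $\Sigma$. Each component of $\Sigma'\setminus\Sigma_0$ is a disc with at least one puncture, so $\Gamma=\pi_1\Sigma_0$ injects into $\pi_1\Sigma'$. Choose one ray in each Stokes interval. The lifts of these rays are disjoint and issue from the boundary of one lift of $\Sigma_0$. They define a $\Gamma$-equivariant injection $\V\to\V'$ that preserves the cyclic order. Restrict the positive framed local system of Proposition \ref{double} to $\Gamma$ and $\V$. These restrictions are positive, and they converge to $\Psi(q)$.
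\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We now have a continuous map $\Psi:Q\to\T$. Both its injectivity and its properness rest on the following lemma.

\begin{lem}\label{infinite}
Let $(\rho,F)$ be crowned, and let $m$ be an equivariant map with a frame satisfying \eqref{asymp}. Suppose that $\rho$ fixes $\zeta\in\partial_\infty\Y$, and let $\xi$ be the unit vector field along $m$ that points to $\zeta$. Then $\int_\Sigma|[\xi,dm]|^2=\infty$.
\end{lem}

\begin{proof}
Suppose that the integral is finite. The Hessian of a Busemann function is $|\ad\xi|$, so $|\nabla\xi|=|[\xi,dm]|$. Use the frame to regard $\xi$ as a $\fp$-valued function near a puncture, and let $\xi^\perp$ be its component orthogonal to $\fa$. By \eqref{asymp}, and since $|\alpha(\lambda)|\ge|dz/z|$ near the puncture,
\[
\int\big(|d\xi|^2+|z|^{-2}|\xi^\perp|^2\big)<\infty
\]
over any sector of finite angle. So there is a sequence of circular arcs across the sector, with radii tending to zero, on which $\xi$ converges uniformly to a constant vector in $\fa$.

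On the other hand, write $\zeta=g_ju\zeta_j$ with $u\in w_jU^+w_j^{-1}$. Along a ray in $J_j$ we have $\exp(-\phi)\,u\exp(\phi)\to1$, so $\xi\to\zeta_j$. Hence $\zeta_j$ is independent of $j$, which contradicts Lemma \ref{irred}.
\end{proof}

\subsection*{Injectivity}

\begin{prop}\label{inj}
Let $q\in Q$, with harmonic map $h$ and $\Psi(q)=(\rho,F)$. Any $\rho$-equivariant harmonic map $h'$ asymptotic to $(F,\PP)$ equals $h$. In particular, $\Psi$ is injective.
\end{prop}

\begin{proof}
The distance from $h$ to $h'$ is a bounded subharmonic function on $\Sigma$, so it is constant. Let $\exp_h\xi=h'$. By \eqref{second} we have $\mathcal H=0$, so $\xi$ is parallel and $[\xi,dh]=0$. If $\xi\ne0$, the geodesic rays in the direction $\xi$ all end at a single point $\zeta$, which $\rho$ fixes. This contradicts Lemma \ref{infinite}.
\end{proof}

\subsection*{Properness}

\begin{prop}\label{proper}
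If $\Psi(q^\nu)$ converges in $\T$, then $q^\nu$ has a subsequence that converges in $Q$.
\end{prop}

\begin{proof}
Choose convergent representatives $(\rho^\nu,F^\nu)\to(\rho,F)$, with harmonic maps $h^\nu$ and with the model maps $m^\nu\to m$ of Lemma \ref{model}. Let $\exp_{m^\nu}\xi^\nu=h^\nu$. The function $|\xi^\nu|$ is bounded on $\Sigma$, and we let $M_\nu$ be its supremum.

By \eqref{second}, $\Delta|\xi^\nu|\ge-C$. As the function is bounded, this inequality extends across $D$, and Green's formula on $X$ gives
\begin{equation}\label{green}
\int_X(M_\nu-|\xi^\nu|)\le C .
\end{equation}
Next integrate the first formula of \eqref{second} against cutoff functions of $\epsilon\log|z|$. Their Laplacians have $L^1$-norm $O(\epsilon)$, so in the limit $\epsilon\to0$ we get
\begin{equation}\label{mass}
\int_\Sigma\mathcal H^\nu\le CM_\nu .
\end{equation}
By \eqref{hess}, the energy of $h^\nu$ on each compact set is $O(1+M_\nu)$. By the Bochner inequality and the mean value inequality,
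\begin{equation}\label{grad}
|dh^\nu|=O\big(\sqrt{1+M_\nu}\big)\quad\text{on compact sets.}
\end{equation}

Suppose that $M_\nu\to\infty$ along a subsequence. By \eqref{green} and \eqref{grad}, $|\xi^\nu|/M_\nu\to1$ locally uniformly, while the image under $h^\nu$ of any compact subset of $\widetilde\Sigma$ has diameter $o(M_\nu)$. So, along a further subsequence, $h^\nu(x)$ converges to a point $\zeta\in\partial_\infty\Y$ that is independent of $x$. By equivariance, $\rho$ fixes $\zeta$. Moreover $\xi^\nu/M_\nu$ converges to the unit field $\xi$ along $m$ that points to $\zeta$. Divide \eqref{mass} by $M_\nu$, and use the second inequality of \eqref{hess} and Fatou's lemma. We obtain
\[
\int_\Sigma\langle\,|\ad\xi|\,dm,dm\rangle\le C,
\]
which contradicts Lemma \ref{infinite}.

So $M_\nu$ is bounded. By \eqref{grad}, $q^\nu=I(\partial h^\nu)$ is bounded on compact sets, and Lemma \ref{base} gives a convergent subsequence.
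\end{proof}

\subsection*{Finishing the proof}

Compose $\Psi$ with the closed embedding of Proposition \ref{teich}. The result is a continuous, injective and proper map from the non-empty manifold $Q$ to a connected manifold of the same dimension $\mathbf d$. By Invariance of Domain it is a homeomorphism. Hence $\Psi:Q\to\T$ is a homeomorphism.

By Proposition \ref{stokes}, the metric residues of $\Psi(q)$ are $-4\pi\im c$. So $\Psi$ restricts to a homeomorphism $Q(\PP)\to\T(\PP)$. Its surjectivity gives the existence statement of Theorem \ref{thm1}, and Proposition \ref{inj} gives the uniqueness. Its inverse is the map of Theorem \ref{thm2}. \qed

\subsection*{Polynomial differentials}

\begin{proof}[Proof of Corollary \ref{poly}]
Take $G=\mathrm{PGL}_N(\R)$, and let $P$ have as entries the $N$ branches of $(-z^d)^{1/N}dz$. It is isoclinic of slope $1+d/N$ at infinity. The element $w$ is an $N$-cycle, so $\fa^w=0$ and there is no residue condition. The map from distinct eigenvalues to the characteristic polynomial is locally invertible. By homogeneity, the eigenvalues are therefore within $o(1/z)$ of those of $P$ exactly when $q_j=o(z^{(j-1)d/N-1})$ for all $j$. So $Q$ is the stated affine space, and $\mathbf d=(N-1)(d-1)$.

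The leading terms of the entries of $a$ form a rotating regular $N$-gon. The $i$ entries of largest real part are consecutive vertices of it, and this set shifts by one step at a time. The $i$-dimensional subspace of the Stokes flag changes exactly at these shifts. In one turn, the line takes $N+d$ successive values $p_1,\dots,p_{N+d}$. By induction on $i$, each $i$-dimensional subspace is spanned by $i$ consecutive $p_l$, and any $N$ cyclically consecutive $p_l$ are independent. Conversely, any polygon with this independence property defines flags satisfying (a).

The lines of a positive tuple of flags form a convex polygon \cite[\S9]{FG}. By (b), the $p_l$ therefore have lifts whose ordered minors are nonnegative. The cyclically consecutive minors are non-zero, and so all the minors are positive \cite{Pos}. Thus $\T$ embeds as a closed subset of the space of convex polygons. That space is the positive Grassmannian $\mathrm{Gr}_{>0}(N,N+d)$ modulo the positive torus, a cell of dimension $(N-1)(d-1)$. As $\T\cong Q$ is a manifold of the same dimension, the embedding is onto.
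\end{proof}

\end{document}
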